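# A complex hyperbolic analogue of Mirzakhani's recursion for Weil–Petersson volumes

Claude

*Autonomous unpublished manuscript*

*Abstract.* We compute the volumes of moduli spaces of representations of bordered surface groups in $PU(N+1,1)$ with nearly maximal Toledo invariant, in every genus and every dimension. These quotients by the mapping class group have finite volume, with no cut-off or weight. The answer combines Witten's formula for flat $U(N)$ connections with the deformation of Mirzakhani's polynomials that underlies the $q$-analogue of Do and Norbury. The deformed kernels arise as average gaps in a McShane identity.

*2020 Mathematics Subject Classification.* 32G15, 53D30, 57K20

## 1 Introduction

Let $S$ be a compact oriented surface of genus $g$ with $n\geq1$ boundary components, and put $|\chi|=2g-2+n>0$. Hyperbolic structures on $S$ with geodesic boundary are given by representations $\pi_1S\to PU(1,1)$ of maximal Toledo invariant. Fixing the boundary lengths and dividing by the pure mapping class group $\Gamma$ gives a symplectic orbifold, whose volume is the Weil–Petersson volume $V^{\rm WP}_{g,n}(L_1,\dots,L_n)$. Mirzakhani [Mir] integrated a McShane identity to show that these volumes satisfy

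$$
\begin{aligned}
L_1V_{g,n}(L_1,\mathbf L_K)={}&\sum_{j=2}^n\int_0^\infty xR(L_1,L_j,x)\,V_{g,n-1}(x,\mathbf L_{K\setminus\{j\}})\,dx\\
&+\frac12\int_0^\infty\!\!\int_0^\infty xyD(L_1,x,y)\Big[V_{g-1,n+1}(x,y,\mathbf L_K)+\!\!\sum_{\substack{g_1+g_2=g\\ I\sqcup J=K}}\!\!V_{g_1,|I|+1}(x,\mathbf L_I)V_{g_2,|J|+1}(y,\mathbf L_J)\Big]dx\,dy.
\end{aligned}\tag{1}
$$

Here $K=\{2,\dots,n\}$, and the base cases are $V_{0,1}=V_{0,2}=0$, $V_{0,3}=1$ and $V_{1,1}(L)=\frac1{2L}\int_0^\infty xD(L,x,x)\,dx$. The kernels vanish at $L=0$ and satisfy

$$
\partial_LD(L,x,y)=H(x+y,L),\qquad \partial_LR(L,L',x)=\tfrac12\big(H(x,L+L')+H(x,L-L')\big),
$$

where $H(x,y)=(1+e^{(x+y)/2})^{-1}+(1+e^{(x-y)/2})^{-1}$.

The recursion depends on $H$ only through its odd moments, which have the form

$$
\int_0^\infty\frac{x^{2k+1}}{(2k+1)!}H(x,y)\,dx=[z^{2k+2}]\;b(z)\cosh(yz),\qquad b(z)=\exp\sum_{j\geq1}\frac{\zeta_{2j}}{j}(4z^2)^j.\tag{2}
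$$

If $\zeta_2,\zeta_4,\dots$ are treated as indeterminates, then (1) and (2) define polynomials $V_{g,n}(\mathbf L;\zeta_2,\zeta_4,\dots)$. For example, $V_{1,1}=\frac1{48}L^2+\frac12\zeta_2$. Mirzakhani's case is $\zeta_{2j}=\zeta(2j)$, for which $b(z)=2\pi z/\sin2\pi z$. Do and Norbury [DN] obtained their $q$-analogue by taking the $\zeta_{2j}$ to be $q$-zeta values, and asked what geometry lies behind the deformed kernels.

An older question is whether Mirzakhani's computation extends to larger Lie groups. McShane identities are known in considerable generality [LM, KKT], but Choi and Jung [CJ] showed that the mapping class group has infinite covolume on Hitchin components of higher rank. Finite volumes have been obtained there after imposing bounds [Sun] or inserting a weight [Cao].

This paper addresses both questions through complex hyperbolic geometry. Let $G=PU(N+1,1)$ with $N\geq1$. The conjugacy class of a loxodromic element of $G$ is given by a length $L>0$ and the class of a rotation $u\in U(N)$. Orient the boundary curves $\gamma_1,\dots,\gamma_n$ with $S$ on their right. A representation $\rho:\pi_1S\to G$ with loxodromic boundary has boundary data $(L_i,u_i)$ and a Toledo invariant $\mathrm{Tol}(\rho)\leq|\chi|$, see [BIW]. Its *deficit* is

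$$
Q=\pi\big(|\chi|-\mathrm{Tol}(\rho)\big)\geq0 .
$$

For a constant $Q_0>0$, let $\mathcal X_{g,n}$ be the space of conjugacy classes of such representations with $Q<Q_0$. Let $\mathcal T_{g,n}\subset\mathcal X_{g,n}$ consist of those for which every simple closed curve is loxodromic, and define

$$
\mathcal M_{g,n}=\mathcal T_{g,n}/\Gamma .
$$

Almost every point outside $\mathcal T_{g,n}$ turns out to be recurrent under a Dehn twist. So the volume of $\mathcal M_{g,n}$ is the covolume of $\Gamma$ on all of $\mathcal X_{g,n}$.

We use the measure $\mu$ induced by Haar measure on $G$, as in Definition 4. By the comparison of torsion and symplectic volume [Wit, HP], it is a constant multiple of Goldman's symplectic volume at fixed boundary data times the measure $\prod dL_i\,du_i$. The proofs use only the Haar measure definition.

For a highest weight $\lambda=(\lambda_1\geq\dots\geq\lambda_N)$ of $U(N)$, write $\mathrm{ch}_\lambda$ for the character, put $|\lambda|=\sum\lambda_m$, and set

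$$
\nu_m=2\lambda_m+N+1-2m+|\lambda|,\qquad m=1,\dots,N.
$$

Define $W^\lambda_{g,n}(\mathbf L;Q)$ by its Laplace transform, which is the following rational function of $t$.

$$
\int_0^\infty e^{-tQ}\,W^\lambda_{g,n}(\mathbf L;Q)\,dQ=\frac{V_{g,n}(\mathbf L;\zeta_2,\zeta_4,\dots)}{\prod_{m=1}^N(t-i\nu_m)^{2|\chi|}},\qquad \zeta_{2j}=\zeta(2j)+\sum_{m=1}^N\frac1{(\nu_m+it)^{2j}}.\tag{3}
$$

**Theorem 1.** *There is a constant $Q_0>0$, independent of $g$, $n$ and $N$, for which the following holds. Every bounded Borel function $f(\mathbf L,Q)$ with compact support in $(0,\infty)^n\times[0,Q_0)$ is integrable over $\mathcal M_{g,n}$, and*

$$
\int_{\mathcal M_{g,n}}f(\mathbf L,Q)\prod_{i=1}^n\mathrm{ch}_\lambda(u_i)\,d\mu=\Big(\frac{(-1)^{|\lambda|}}{\dim\lambda}\Big)^{|\chi|}\int f(\mathbf L,Q)\,W^\lambda_{g,n}(\mathbf L;Q)\,d\mathbf L\,dQ .
$$

*The corresponding integral vanishes if the $n$ irreducible characters are not all equal.*

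By the Peter–Weyl theorem, this determines the volume as a measure on the space of boundary data. The characters and the power of $\dim\lambda$ are those of Witten's formula for flat $U(N)$ connections [Wit].

For $G=PU(2,1)$ we have $\nu_1=3\lambda$, so $W^\lambda_{g,n}=e^{3i\lambda Q}W^0_{g,n}$. The rotations are therefore uniformly distributed subject to $u_1\cdots u_n=(-1)^ne^{3iQ}$, and the volume is the polynomial $W^0_{g,n}\in\mathbb Q[\pi^2][L_1^2,\dots,L_n^2,Q]$. The first cases are as follows.

$$
\begin{aligned}
W^0_{0,3}&=Q\\
W^0_{1,1}&=\tfrac1{48}Q\,(L^2+4\pi^2-4Q^2)\\
W^0_{0,4}&=\tfrac1{12}Q^3(L_1^2+L_2^2+L_3^2+L_4^2+4\pi^2)-\tfrac1{10}Q^5\\
W^0_{1,2}&=\tfrac16Q^3\,V^{\rm WP}_{1,2}(L_1,L_2)-\tfrac1{720}Q^5(3L_1^2+3L_2^2+14\pi^2)+\tfrac1{420}Q^7
\end{aligned}
$$

The second main result explains where the deformed kernels come from. An oriented simple arc $a$ from $\gamma_1$ to itself determines a pair of pants, and with it a gap $\mathcal G_a(\rho)$, defined in equation (7). A pair of pants is made of two ideal triangles. Each has a deficit $X_i\geq0$, which measures how far it is from lying in a complex line. Put

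$$
D_\Theta(L,x,y)=2\log\left|\frac{1+e^{(L-x-y)/2+i\Theta}}{1+e^{(-L-x-y)/2+i\Theta}}\right| ,
$$

so that $D_0$ is Mirzakhani's kernel $D$.

**Theorem 2.** *For almost every $\rho\in\mathcal T_{g,n}$ we have $L_1=\sum_a\mathcal G_a(\rho)$, and the series converges absolutely. Over the pairs of pants with given deficit, boundary rotations and boundary lengths $L,x,y$, the mean of the gap equals the mean of $\frac12D_{X_1-X_2}(L,x,y)$.*

The one-holed torus with $N=1$ illustrates how Theorem 1 follows. Here $X_1$ is uniform on $[0,Q]$ and $X_2=Q-X_1$, so unfolding the identity suggests

$$
W^0_{1,1}=\frac1{2L}\int_0^Q\!\!\int_0^\infty xD_{2X-Q}(L,x,x)\,dx\,dX=\int_0^Q\frac{L^2+4\pi^2-12(2X-Q)^2}{48}\,dX=\frac{Q(L^2+4\pi^2-4Q^2)}{48}.
$$

There is an obstacle that does not occur in real hyperbolic geometry. Gluing along a loxodromic curve can create an elliptic curve that crosses it, so the unfolded integral also sees representations outside $\mathcal T_{g,n}$. We prove that their total contribution is exactly zero.

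The vectors $\nu$ are Zariski dense in $\mathbb C^N$. So for $N\geq3g-3+n$, the volumes in Theorem 1 determine the whole polynomial $V_{g,n}(\mathbf L;\zeta_2,\zeta_4,\dots)$, and hence the $q$-volumes of [DN]. In both settings $b(z)$ is a product of factors $(1-4z^2/c^2)^{-1}$. For Do and Norbury, $c$ runs over the numbers $q^{-m/2}-q^{m/2}$. Here it runs over the positive integers and the numbers $\nu_m+it$. We do not claim that the $q$-specialisation is itself the volume of a space. The optimal value of $Q_0$ and the case of closed surfaces also remain open.

The closest precedent for Theorem 1 is the work of Turiaci and Witten [TW] on $\mathcal N=2$ JT supergravity, which builds on [SW] and gives one Mirzakhani recursion for each $R$-charge. The weight $\lambda$ plays the role of that charge. Our gaps are logarithms of cross ratios, as in Labourie–McShane [LM] and Kim–Kim–Tan [KKT], and we assume no discreteness. Triangulation coordinates for $PU(2,1)$ appear in [MW], and a domain of discontinuity for the one-holed torus is constructed in [LMP]. Section 3 adapts Thurston's pleated surfaces and the bending estimates of Epstein and Marden [EM].

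Section 2 computes the measure and the mean gap on pairs of pants, and Section 3 proves the McShane identity. Theorem 2 is the combination of Propositions 6 and 9. Section 4 removes the contribution of elliptic curves and proves Theorem 1.

## 2 A complex hyperbolic deformation of Mirzakhani's kernels

We begin with some standard geometry, for which we refer to [Gol]. Complex hyperbolic space is the domain $\mathbb B=\{(z,w)\in\mathbb C^N\times\mathbb C:\operatorname{Im}w>|z|^2\}$, with distance given by

$$
\cosh\frac d2=\frac{|w-\bar w'-2i\langle z,z'\rangle|}{2\sqrt{(\operatorname{Im}w-|z|^2)(\operatorname{Im}w'-|z'|^2)}} .\tag{4}
$$

Its curvature lies in $[-1,-\frac14]$, and complex lines have curvature $-1$. The boundary sphere consists of $\infty$ and the Heisenberg group $\mathcal H=\{\operatorname{Im}w=|z|^2\}$, with product

$$
(z,w)(z',w')=(z+z',\,w+w'+2i\langle z',z\rangle).
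$$

The same formula defines an isometric action of $\mathcal H$ on $\mathbb B$. The stabiliser of $0$ and $\infty$ is $Z=\mathbb R\times U(N)$, where $h=(\ell,u)$ acts by $(z,w)\mapsto(e^{\ell/2}uz,e^\ell w)$. Loxodromic elements are the conjugates of elements of $Z^+=\{\ell>0\}$. We write $dh=d\ell\,du$, with $du$ a probability measure, and define the class function

$$
\Delta(h)=2\,|\sinh(\ell/2)|\,\big|\det(e^{\ell/4}u-e^{-\ell/4})\big|^2 .
$$

For $\eta=(z,w)\in\mathcal H\setminus\{0\}$, put $X=\arg w\in[0,\pi]$ and $v=z/|z|$, and define

$$
r(\eta)=e^{iX}\big(1+(e^{2iX}-1)vv^*\big)\in U(N).
$$

Since $\eta^{-1}=(-z,-\bar w)$, we have $r(\eta^{-1})=-r(\eta)^{-1}$. Put $\kappa=N+1$ and $d\eta=\pi^{-N}dz\,d(\operatorname{Re}w)$. Polar coordinates give

$$
\frac{d\eta}{|w|^{\kappa}}=d\log|w|\;d\omega,\qquad d\omega=\frac{\sin^{N-1}X}{(N-1)!}\,dX\,dv,\tag{5}
$$

where $dv$ is the uniform probability measure on the unit sphere.

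Let $A\in G$ and suppose that $p,Ap\in\mathcal H$. The isometry $A_0=(Ap)^{-1}\circ A\circ p$ fixes $0$ and acts on the tangent hyperplane $\{dw=0\}$ by a similarity $A'(p)^{1/2}u_A(p)$, with $u_A(p)\in U(N)$. These quantities satisfy the chain rule, and the Jacobian of $A$ on $\mathcal H$ is $A'(p)^\kappa$. If $\eta=p^{-1}p'$ and $\tilde\eta=(Ap)^{-1}(Ap')$, then

$$
|w(\tilde\eta)|^2=A'(p)A'(p')\,|w(\eta)|^2,\qquad r(\tilde\eta)=u_A(p')\,r(\eta)\,u_A(p)^{-1}.\tag{6}
$$

To see this, differentiate the inversion $\iota(z,w)=(z/w,-1/w)$ to get $\iota'(\eta)=|w|^{-2}$ and $u_\iota(\eta)=r(\eta)^{-1}$. The isometry $\iota A_0\iota^{-1}$ fixes $\infty$, so its similarity is constant, and it equals $A'(p)^{-1/2}u_A(p)$. Now apply the chain rule at $\eta$ to $\iota A_0=(\iota A_0\iota^{-1})\iota$.

Cartan's invariant $\mathbb A$ is the alternating $G$-invariant cocycle on triples of boundary points with $\mathbb A(\infty,0,\eta)=\frac\pi2-X(\eta)$. A *framing* of $\rho$ is a choice of boundary fixed point for each $\rho(\gamma_i)$. It sends the vertices of a lifted ideal triangulation of $S$ equivariantly to $\partial\mathbb B$. Each positively oriented triangle $T$ then has a deficit $X_T=\frac\pi2-\mathbb A(T)\geq0$. Since $\sum\mathbb A(T)=\pi\,\mathrm{Tol}(\rho)$, we have $Q=\sum X_T$, and we take this as the working definition of $Q$.

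**Proposition 3.** *The deficit is independent of the triangulation and the framing. It is additive under cutting along simple closed curves with loxodromic holonomy.*

*Proof.* Cone off the boundary components. Take any triangulation with the cone points among its vertices, and any equivariant map from the lifted vertices to $\partial\mathbb B$. By the cocycle identity, the sum of $\mathbb A$ over the triangles is unchanged by subdividing or by moving the image of a vertex. This gives the first claim. For the second, put the curve in the 1-skeleton and send all vertices on a lift of it to one fixed point of its holonomy. ∎

We always take $Q_0\leq\pi/2$. Then every triangle has three distinct vertices, for every framing. In particular, $\rho$ fixes no point of $\partial\mathbb B$, so $G$ acts properly by conjugation on these representations.

For fixed $p_0\neq p_0'$, the map $A\mapsto(p,p')=(Ap_0,Ap_0')$ has fibres that are copies of $Z$. By (6), we may normalise Haar measure on $G$ by

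$$
dA=2\,dh\,\frac{dp\,dp'}{|w(p^{-1}p')|^{2\kappa}} .
$$

**Definition 4.** Let $\mu^0$ be the quotient by $G$ of Haar measure on $\operatorname{Hom}(\pi_1S,G)\cong G^{|\chi|+1}$. Define $\mu=\mu^0/\prod_i\Delta(\rho(\gamma_i))$.

Nielsen moves preserve Haar measure, so $\mu$ is $\Gamma$-invariant. We will use Weyl's integration formula, which says that Haar measure on loxodromic elements $AhA^{-1}$ is the image of $\Delta(h)^2\,dh\,dA$ on $Z^+\times G/\mathbb R$.

Now let $P$ be a pair of pants, and suppress $\rho$ from the notation. Write its boundary curves as $\gamma=\beta\alpha$, where $\gamma$ has $P$ on its right and $\alpha,\beta$ have $P$ on their left. Conjugate so that $\gamma=(L,u_\gamma)\in Z^+$, and choose fixed points $p_\alpha$ and $p_\beta$. Define signed lengths and rotations by

$$
\alpha'(p_\alpha)=e^{-x},\qquad\beta'(p_\beta)=e^{y},\qquad u_\alpha=u_\alpha(p_\alpha),\qquad u_\beta=u_\beta(p_\beta).
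$$

The four choices of fixed points give the four signs of $(x,y)$. Both are positive when $p_\alpha$ is attracting and $p_\beta$ is repelling. The *gap* is

$$
\mathcal G=\log\big|w(p_\beta)/w(p_\alpha)\big| .\tag{7}
$$

The triangles $(\infty,p_\alpha,p_\beta)$ and $(\infty,p_\beta,\gamma p_\alpha)$ triangulate $P$. Put $\eta_1=p_\alpha^{-1}p_\beta$ and $\eta_2=p_\beta^{-1}(\gamma p_\alpha)$, and write $z_i,w_i,X_i,r_i,d\omega_i$ for the quantities attached to $\eta_i$.

**Proposition 5.** *Integration of conjugation-invariant functions of framed pairs of pants is given by*

$$
d\mu=dL\,dx\,dy\,du_\alpha\,du_\beta\,d\omega_1\,d\omega_2,
$$

*and in these coordinates*

$$
Q=X_1+X_2,\qquad \log|w_2/w_1|=\tfrac12(L+x+y),\qquad u_\gamma=-r_2u_\beta r_1u_\alpha .
$$

*Proof.* The element $\beta$ maps $(p_\alpha,p_\beta)$ to $(\gamma p_\alpha,p_\beta)$. So (6), with $\eta=\eta_1$ and $\tilde\eta=\eta_2^{-1}$, gives

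$$
|w_2|^2=\beta'(p_\alpha)\beta'(p_\beta)|w_1|^2,\qquad u_\beta(p_\alpha)=-r_2u_\beta r_1 .
$$

The chain rule gives $e^L=\beta'(p_\alpha)\alpha'(p_\alpha)$ and $u_\gamma=u_\beta(p_\alpha)u_\alpha$. This proves the stated relations.

At a fixed point $p$ of a loxodromic element $A$, we have $|\det(1-d_pA)|=\Delta(A)A'(p)^{\kappa/2}$. Hence counting measure on the fixed points, divided by $\Delta(A)$, is $A'(p)^{\kappa/2}\delta(Ap,p)\,dp$. Use $\gamma$ and $\beta$ as free generators, and note that $\delta(\alpha p_\alpha,p_\alpha)=\beta'(p_\alpha)^\kappa\delta(\gamma p_\alpha,\beta p_\alpha)$. For fixed $\gamma$, the measure $d\beta/(\Delta(\alpha)\Delta(\beta))$ on framed representations is therefore

$$
\alpha'(p_\alpha)^{\kappa/2}\beta'(p_\beta)^{\kappa/2}\beta'(p_\alpha)^{\kappa}\;\delta(\gamma p_\alpha,\beta p_\alpha)\,\delta(\beta p_\beta,p_\beta)\;d\beta\,dp_\alpha\,dp_\beta .
$$

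The prefactor equals $e^{\kappa L/2}|w_2/w_1|^\kappa$. By our normalisation of Haar measure, the two delta functions turn $d\beta$ into $2|w_2|^{-2\kappa}dy\,du_\beta$. Weyl's formula for $\gamma$ now shows that $\mu$ is the quotient by dilations of

$$
2\,dL\,du_\gamma\,dy\,du_\beta\;\frac{\Delta(\gamma)e^{\kappa L/2}\,dp_\alpha\,dp_\beta}{|w_1|^\kappa|w_2|^\kappa}=2\,dL\,du_\gamma\,dy\,du_\beta\,\frac{d\eta_1}{|w_1|^\kappa}\frac{d\eta_2}{|w_2|^\kappa}.\tag{8}
$$

The equality holds because $p\mapsto p^{-1}(\gamma p)$ is a diffeomorphism of $\mathcal H$ with Jacobian $\Delta(\gamma)e^{\kappa L/2}$. Apply (5) and divide by dilations, which leaves $d\log|w_2/w_1|=\frac12dx$. Finally, replace the variable $u_\gamma$ by $u_\alpha$. ∎

**Proposition 6.** *For $L$ in a compact subset of $(0,\infty)$ and $Q<\pi/2$, we have $|\mathcal G|\leq C\min(1,e^{-(x+y)/4})$. If $\psi$ is a bounded compactly supported function of $L,x,y,Q$ and the conjugacy classes of $u_\alpha,u_\beta,u_\gamma$, then*

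$$
\int\mathcal G\,\psi\,d\mu=\int\tfrac12D_{X_1-X_2}(L,x,y)\,\psi\,d\mu .
$$

*Proof.* For $\eta=p^{-1}(\gamma p)$, put $\Xi(\gamma,\eta)=\log|w(p)/w(\eta)|$. This is continuous for $p\neq0$ and invariant under dilations, so it is bounded when $L$ lies in a compact set. We have

$$
\mathcal G=\log\left|\frac{w(\eta_2\cdot\gamma\eta_1)}{w(\eta_1\eta_2)}\right|+\Xi(\gamma,\eta_2\cdot\gamma\eta_1)-\Xi(\gamma,\eta_1\eta_2).\tag{9}
$$

The identity

$$
|w_1+w_2|^2-4|z_1|^2|z_2|^2=|w_1|^2+|w_2|^2+2|w_1w_2|\cos Q
$$

shows that $|w(\eta_1\eta_2)|$ is comparable to $|w_1|+|w_2|$, and likewise for $|w(\eta_2\cdot\gamma\eta_1)|$. So $\mathcal G$ is bounded. Also $|w(p_\beta)-w(p_\alpha)|\leq|w_1|+2|w_1w(p_\alpha)|^{1/2}$, which gives $\mathcal G=O(|w_1/w_2|^{1/2})$. This proves the bound.

Next we show that the two $\Xi$ terms in (9) have the same integral. Work with the measure (8) modulo dilations, and put $s=\log|w_2/w_1|$. After integrating over $u_\beta$, the function $\psi$ depends only on $s$ and on

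$$
L,\quad y,\quad Q,\quad\text{the class of }u_\gamma,\quad\text{the class of }u_\gamma(r_2r_1)^{-1}.\tag{10}
$$

Fix $\gamma$ and $\eta=\eta_1\eta_2$, and move the point $\eta_1$ by the pure translations $A$ along the geodesic from $0$ to $\eta$. These satisfy $A'(0)A'(\eta)=1$ and $u_A(0)=u_A(\eta)=1$. By (6), this flow preserves the measure and the product $r_2r_1$, and it translates $s$. It preserves $Q$ because

$$
\mathbb A(\infty,0,\eta_1)+\mathbb A(\infty,\eta_1,\eta)=\mathbb A(\infty,0,\eta)+\mathbb A(0,\eta_1,\eta).
$$

So the push-forward of $\Xi(\gamma,\eta_1\eta_2)\,d\mu$ to the variables $s$ and (10) is invariant under translations of $s$. It is thus a product with Lebesgue measure in $s$, and is also invariant under $s\mapsto L-s$.

On the other hand, the map $(\eta_1,\eta_2)\mapsto(\eta_2,\gamma\eta_1)$ preserves the measure and the data (10). It sends $s$ to $L-s$ and carries one $\Xi$ term to the other. Hence the two terms cancel.

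It remains to average the first term of (9). Multiplying $z_2$ by a unit complex number preserves the measure and $r_2$, and hence $\psi$. Since $2|\langle z_2,z_1\rangle|\leq\operatorname{Im}(w_1+w_2)$, Jensen's formula shows that the mean of $\log|w_1+w_2+2i\langle z_2,z_1\rangle|$ over this circle is $\log|w_1+w_2|$. In the same way, the numerator contributes $\log|w_2+e^Lw_1|$. The result follows on substituting $w_1/w_2=e^{-(L+x+y)/2+i(X_1-X_2)}$. ∎

## 3 A complex hyperbolic McShane identity

In this section we compare a framed representation $\rho\in\mathcal X_{g,n}$ with a family of real hyperbolic surfaces, one for each ideal triangulation $\tau$ of $S$.

An ideal triangle in $\mathbb B$ has three mutually tangent horospheres at its vertices, and these mark a point on each side. So each edge of $\tau$ has a shear, namely the signed distance between its two marked points. Let $S_\tau$ be the hyperbolic surface with these shear coordinates. Its boundary lengths are the $L_i$, since both are given by the same sums of shears. Write $\ell_\tau$ for lengths in $S_\tau$ and $\ell_\rho$ for translation lengths under $\rho$.

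Each lifted edge $e\subset\mathbb H^2$ is identified isometrically with a geodesic in $\mathbb B$. Let $f_e:\mathbb H^2\to\mathbb B$ be the holomorphic isometric embedding that extends this identification. Then $f_{\gamma e}(\gamma x)=\rho(\gamma)f_e(x)$ for $\gamma\in\pi_1S$. Call a point of $\mathbb H^2$ *$\varepsilon$-thick* if every non-trivial deck transformation moves it by at least $\varepsilon$.

**Proposition 7.** *Suppose that the edges $e$ and $e'$ both meet a ball of radius $R$ whose centre is $\varepsilon$-thick. Then $d(f_e,f_{e'})\leq C\sqrt Q$ on that ball, where $C$ depends only on $\varepsilon$ and $R$.*

*Proof.* First let $e$ and $e'$ be two sides of a triangle $T$. Normalise $T$ to be $(\infty,0,1)$ in $\mathbb H^2$ and $(\infty,0,\eta)$ in $\mathbb B$, with $w(\eta)=e^{iX_T}$. Then $f_e(x)=(0,x)$ and $f_{e'}(x)=\eta\cdot(0,x-1)$. By (4) we have $\cosh\frac d2\leq1+X_T/(2\operatorname{Im}x)$, and so

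$$
d\big(f_e(x),f_{e'}(x)\big)\leq2\sqrt{X_T\,\delta},
$$

where $\delta=1/\operatorname{Im}x$ is the width of the corner along the horocycle through $x$.

In general, join $e$ to $e'$ by a geodesic segment in the ball. It crosses finitely many corners. Let $\delta_1,\delta_2,\dots$ be their widths at the centre of the ball. Widths vary by a factor of at most $e^R$ over the ball, and the segment spends length at least $c\delta_i$ in the $i$th corner. So $\sum\delta_i\leq C$.

Fix a corner $k$ of $\tau$, and consider those of its lifts that are crossed and have width in $[\delta,2\delta]$. Move them all to one lift by deck transformations. The images of the centre are $\varepsilon$-separated and lie within $R$ of a segment of length $2R+\log2$. So there are at most $C$ such lifts. Summing dyadically, the lifts of $k$ contribute at most $C\sqrt{X_k\delta_k^*}$, where $\delta_k^*$ is the largest of their widths and $X_k$ is the deficit of the triangle containing $k$. By the Cauchy–Schwarz inequality, the total is at most $C(3Q)^{1/2}(\sum\delta_k^*)^{1/2}\leq C\sqrt Q$. ∎

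The next result fixes the value of $Q_0$. We use the collar lemma freely, see [Bus].

**Proposition 8.** *If $Q_0$ is a sufficiently small absolute constant, then each framed $\rho\in\mathcal X_{g,n}$ has a pants decomposition $B$ with $\sup_\tau\ell_\tau(\beta)<\infty$ for all $\beta\in B$.*

*Proof.* Put $\varepsilon=\frac1{10}$. We claim that for small $Q_0$, the following hold for all $\tau$ and all non-peripheral simple closed curves $\beta$.

1. If the geodesic $\beta$ in $S_\tau$ consists of $\varepsilon$-thick points, then $\ell_\rho(\beta)\geq\frac12\ell_\tau(\beta)$.
2. If $\ell_\tau(\beta)\leq\varepsilon$, then $\ell_\rho(\beta)\leq2\varepsilon$.

For the first, take points $x_i$ on the axis of $\beta$ at spacing $R$, and edges $e_i$ within distance 1 of $x_i$. Put $P_i=f_{e_i}(x_i)$. If $Q_0$ is small in terms of $R$, then Proposition 7 gives $|d(P_i,P_{i+k})-kR|\leq1$ for $k=1,2$. For a large absolute constant $R$, the local-to-global principle in Gromov hyperbolic spaces [GH, Chapter 5] then gives $d(P_0,P_i)\geq\frac12Ri$. By Proposition 7 again, $\rho(\beta)^mP_0$ lies within $R+1$ of $P_i$ for $i=\lfloor m\ell_\tau(\beta)/R\rfloor$. This proves the first claim.

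For the second, take a point $x$ in the collar that $\beta$ moves by exactly $\varepsilon$. It is $\varepsilon$-thick. For an edge $e$ within distance 1 of $x$, the point $\rho(\beta)f_e(x)=f_{\beta e}(\beta x)$ lies within $\varepsilon+C\sqrt Q\leq2\varepsilon$ of $f_e(x)$.

Now suppose that $\ell_\tau(\beta)\leq\varepsilon$, and let $\tau'$ be any other triangulation. We show that $\ell_{\tau'}(\beta)<5\varepsilon$. A framed representation is assembled from one model triangle for each $T\in\tau$, depending continuously on $X_T$, and one gluing element of $Z$ for each edge, whose translation part is the shear. Keep the gluing elements and replace each $X_T$ by $sX_T$. This gives a path $\rho_s$ in $\mathcal X_{g,n}$, for $0\leq s\leq1$, along which $S_\tau$ is constant.

At $s=0$ all triangles lie in one complex line, so $S_{\tau'}=S_\tau$. By the second claim, $\ell_{\rho_s}(\beta)\leq2\varepsilon$ for all $s$. A simple geodesic of length $5\varepsilon$ consists of $\varepsilon$-thick points, so by the first claim $\ell_{\tau'}(\beta)$ never equals $5\varepsilon$ along the path. By continuity it stays below $5\varepsilon$.

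It follows that the non-peripheral curves with $\ell_\tau\leq\varepsilon$ for some $\tau$ have length less than $\frac12$ in every $S_\tau$. In particular, they are pairwise disjoint. Extend them to a pants decomposition $B$. In every $S_\tau$, each added curve $\beta$ avoids the collars of all geodesics of length at most $\varepsilon$. So $\ell_\tau(\beta)\leq2\ell_\rho(\beta)$ by the first claim. ∎

We now recall the structure of simple geodesics from [McS, BS]. Give the interior of $S$ a complete hyperbolic metric of finite area, which we call the reference metric. Lift it to the upper half-plane so that $\gamma_1$ acts by $\xi\mapsto\xi+1$. An *arc* is a simple geodesic joining two cusps, and a *loop* is an oriented arc with both ends at the first cusp. Let $\mathcal S\subset\mathbb R$ be the closed set of endpoints of vertical geodesics that project to simple geodesics. Let $\mathcal S'$ be $\mathcal S$ with the endpoints of loops removed. We use the following facts.

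- The set $\mathcal S$ has Hausdorff dimension zero, and endpoints of arcs are dense in it.
- The set $\mathcal S'$ is closed, and its complementary intervals $(a_-,a_+)$ correspond to the lifts of loops $a$.
- If $a$ determines the pair of pants $\gamma_1=\beta\alpha$, then $a_-$ is the attracting fixed point of $\alpha$ and $a_+$ is the repelling fixed point of $\beta$. When one of these curves is peripheral, the corresponding point is its cusp.
- We have $a_+-a_-=(1+e^{(\ell(\alpha)+\ell(\beta))/2})^{-1}$. Since the number of simple multicurves grows polynomially with length, $\sum_a(a_+-a_-)^c<\infty$ for all $c>0$.

Frame $\rho$ by attracting fixed points. If $\rho(\alpha)$ and $\rho(\beta)$ are loxodromic, then $a_-$ and $a_+$ determine fixed points $p_\alpha$ and $p_\beta$, using the framing in the peripheral case. Let $\mathcal G_a(\rho)$ be the gap (7).

Call $\rho$ *generic* if the image of every non-trivial element has distinct eigenvalues. Almost every $\rho$ is generic. Indeed, each condition is the non-vanishing of a discriminant on the connected Zariski dense subset $G^{|\chi|+1}$ of $PGL_{N+2}(\mathbb C)^{|\chi|+1}$, and it holds for a Schottky group in an irreducible copy of $PSL_2(\mathbb C)$.

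For generic $\rho$, a non-trivial element that is not loxodromic is elliptic and has no fixed point on $\partial\mathbb B$. Two non-commuting elements then have no common fixed point on $\partial\mathbb B$, because their commutator would fix it without being loxodromic.

Let $E=E(\rho)$ be the set of simple closed curves with elliptic holonomy. Call a family of arcs *tame* if there is a bound on the lengths of their segments that stay within distance 1 of a lift of a curve in $E$. Fix an equivariant continuous map $o$ from the reference half-plane to $\mathbb B$, and normalise $\rho(\gamma_1)\in Z^+$. For $\xi\in\mathcal S'$, let $p_\xi$ be the framing point if $\xi$ is a cusp. Otherwise let it be the limit of $o$ along the vertical ray, when this exists. Put $F_\rho(\xi)=\log|w(p_\xi)|$.

**Proposition 9.** *Let $\rho\in\mathcal X_{g,n}$ be generic. Then the curves in $E$ are pairwise disjoint. Let $\mathcal J=[\xi_0,\xi_1]$ have endpoints in $\mathcal S'$, and suppose that the arcs ending in some neighbourhood of $\mathcal J$ form a tame family. Then $F_\rho$ is defined and Hölder continuous on $\mathcal S'\cap\mathcal J$, and*

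$$
\sum_{a\in\mathcal J}\mathcal G_a(\rho)=F_\rho(\xi_1)-F_\rho(\xi_0),\tag{11}
$$

*with absolute convergence. If $T$ is an automorphism that fixes $\gamma_1$ and represents the Dehn twist about a curve in $E$, then the bounds on $F$ and its Hölder constants are uniform over the representations $\rho\circ T^k$.*

*In particular, if $E$ is empty then $\sum_a\mathcal G_a(\rho)=L_1$, where the sum is over all loops.*

*Proof.* Take $B$ from Proposition 8, and for now let $E$ denote the set of elliptic curves in $B$. Let $S_0$ be the complement in the reference metric of the cusp regions bounded by horocycles of length 1. A simple geodesic leaves $S_0$ only to run straight into a cusp. We first prove the following claim.

*For $a$ in a tame family, $o$ maps the part of a lift of $a$ lying over $S_0$ to a uniform quasi-geodesic. This follows the oriented geodesic between the framing points of $a$ at uniformly bounded distance.*

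Choose $\tau$ containing $a$, so that $f_a$ maps $a$ isometrically onto that geodesic. Let $b_1,\dots,b_m$ be the lifts of curves in $B$ crossed by $a$, and let $b_0$ and $b_{m+1}$ be the peripheral lifts at its ends. We identify lifts with generators of their stabilisers. Since $a$ is simple, the pairs $(b_i,b_{i+1})$ fall into finitely many conjugacy classes.

The pairs of pants of $S_\tau$ have cuff lengths bounded independently of $\tau$, so they lie in a compact family once cusps are allowed. Hence, for a uniform $C$, the convex sets of points moved at most $C$ by $b_i$ and by $b_{i+1}$ intersect. The segment of $a$ between $b_i$ and $b_{i+1}$ runs from one set to the other. Since triangles are thin, it contains a point $x_i$ that both elements move a bounded distance. By the collar lemma, $x_i$ is uniformly thick. The same argument in the reference metric gives a point $y_i$ on $a$. The points $y_0$ and $y_m$ lie within bounded distance of the places where $a$ enters and leaves $S_0$.

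By Proposition 7, both $\rho(b_i)$ and $\rho(b_{i+1})$ move $f_a(x_i)$ a bounded distance. They also move $o(y_i)$ a bounded distance. As they have no common fixed point at infinity, the set of such points is bounded. Therefore

$$
d\big(f_a(x_i),o(y_i)\big)\leq C .
$$

The points $f_a(x_i)$ occur in order along a geodesic, and the collar lemma gives $d(x_i,x_j)\geq c(|i-j|-1)$.

The reference segment $[y_{i-1},y_i]$ stays within bounded distance of the axis of $b_i$. If $b_i$ lies over $E$, then its length is bounded by tameness. Otherwise $\rho(b_i)$ is loxodromic, and $o$ maps the segment to a uniform quasi-geodesic. In both cases $d(y_{i-1},y_i)\leq Cd(x_{i-1},x_i)+C$. Summing gives $d(y_i,y_j)\leq Cd(x_i,x_j)+C$, and the claim follows.

Let $\alpha\notin E$ be a non-peripheral simple closed curve. The images of an arc crossing $\alpha$ under powers of the twist about $\alpha$ form a tame family, and they follow $\alpha$ for arbitrarily long. By the claim, $\rho(\alpha)$ is loxodromic. So $E$ is the set of all elliptic simple closed curves, and these are disjoint.

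By density of arcs, the claim extends to every ray ending in $\mathcal S'\cap\mathcal J$. So $p_\xi$ exists, and the geodesic from the framing point of $\gamma_1$ to $p_\xi$ meets a fixed bounded set. This holds for both framings of $\gamma_1$, so $p_\xi$ stays in a compact subset of $\partial\mathbb B\setminus\{0,\infty\}$.

The rays ending at distinct points $\xi$ and $\xi'$ travel together over $S_0$ for time at least $\log|\xi-\xi'|^{-1}-C$. By the claim, $p_\xi$ and $p_{\xi'}$ are then within $C|\xi-\xi'|^c$ of each other. Hence $F_\rho$ is bounded and Hölder continuous.

Tameness prevents $a_\pm\in\mathcal J$ from spiralling onto $E$. So $\mathcal G_a=F_\rho(a_+)-F_\rho(a_-)$, and the sum in (11) converges absolutely. Cover $\mathcal S'\cap\mathcal J$ by finitely many disjoint intervals $I$ with endpoints in $\mathcal S'$ and with $\sum|I|^c$ arbitrarily small. The increments of $F_\rho$ over these intervals and over the gaps between them telescope. This proves (11).

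The constants depend on $\rho$ only through the bound in Proposition 8, the conjugacy classes of the restrictions to the pairs of pants of $B$, and a bound on $\rho$ of a generating set. Twisting about a curve in $E$ leaves the first two unchanged. The third stays bounded, since the powers of an elliptic element are bounded. This gives the uniformity.

If $E$ is empty, take $\mathcal J=[\xi,\xi+1]$ and use $F_\rho(\xi+1)=F_\rho(\xi)+L_1$. ∎

## 4 A complex hyperbolic deformation of Weil–Petersson volumes

For a countable group acting by measure-preserving maps, a *partition of unity* is a measurable function $\theta\geq0$ whose translates sum to 1 almost everywhere. The integral of an invariant function $\Phi$ over the quotient is $\int\theta\Phi$, which does not depend on $\theta$. The existence of a partition of unity for $\Gamma$ on $\mathcal T_{g,n}$ is part of Theorem 1.

We argue by induction on $|\chi|$. In Propositions 10 and 11 we take $(g,n)\neq(0,3)$ and assume Theorem 1 for smaller values of $|\chi|$. Fix a function

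$$
\Psi=f(\mathbf L,Q)\prod_i\mathrm{ch}_{\lambda^{(i)}}(u_i),
$$

with $f$ as in that theorem.

For a loop $a$, let $P$ be its pair of pants, with boundary $\gamma_1=\beta\alpha$, and let $S'$ be the complement of $P$. Let $\Gamma_a$ be the stabiliser of $a$. Let $\mathcal X_a\subset\mathcal X_{g,n}$ consist of the representations for which every simple closed curve disjoint from $a$ is loxodromic. Write $\mathcal M(S')$ for the product of the moduli spaces of the components of $S'$. For an annulus, this means $Z^+$ with measure $dh$ and deficit zero.

**Proposition 10.** *The group $\Gamma_a$ has a partition of unity on $\mathcal X_a$, and*

$$
\int_{\mathcal X_a/\Gamma_a}\Psi\,\mathcal G_a\,d\mu=\int_{\mathcal M(S')}\mathsf t\int\Psi\;\tfrac12D_{X_1-X_2}(L_1,x,y)\;dL_1\,d\omega_1\,d\omega_2\;d\mu ,\tag{12}
$$

*with absolute convergence. Here $\mathsf t$ is the product of the lengths of the distinct non-peripheral curves among $\alpha$ and $\beta$. On the right side, $Q=Q(S')+X_1+X_2$ and $u_1=-r_2u_\beta r_1u_\alpha$, and $u_\alpha$ and $u_\beta$ are averaged over their conjugacy classes.*

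*Proof.* Suppose first that $S'$ has no annular component. Up to homotopy, $S$ is obtained from $S'$ by attaching a band from $\alpha$ to $\beta$. So $\rho$ is given by its restriction to $S'$, trivialised so that $\alpha$ and $\beta$ have holonomies $h_\alpha,h_\beta\in Z^+$, together with the holonomy $A\in G$ across the band. In these terms $d\mu^0=d\mu^0_{S'}\,dA$, and the restriction of $\rho$ to $P$ is $(h_\alpha,Ah_\beta A^{-1})$.

The group $\Gamma_a$ is an extension of the mapping class group of $S'$ by the twists about $\alpha$ and $\beta$. These multiply $A$ by $h_\alpha$ on the left and by $h_\beta$ on the right. A fundamental domain for the twists is obtained by confining the closest points of the two axes to one period of each. Together with the inductive hypothesis, this gives a partition of unity.

The class of $\rho|_P$ depends only on the image of $A$ in $\mathbb R\backslash G/\mathbb R$, so the twists contribute the factor $\mathsf t$. The measure on $\mathcal X_a/\Gamma_a$ therefore pushes forward to $\mathsf t\,d\mu_{S'}\,d\mu^{h_\alpha,h_\beta}$, where

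$$
d\mu^{h_\alpha,h_\beta}=\frac{\Delta(h_\alpha)\Delta(h_\beta)}{\Delta(\rho(\gamma_1))}\,dA\qquad\text{on }\mathbb R\backslash G/\mathbb R .
$$

If $S'$ has an annular component, apply Weyl's formula to its holonomy. This supplies the measure $\Delta(h)^2dh$ and one of the two quotients by $\mathbb R$, and there is one twist fewer. The same expression results.

Weyl's formula, applied to both $\alpha$ and $\beta$, also shows that $\int\mu^{h_\alpha,h_\beta}dh_\alpha dh_\beta$ is the measure $\mu$ on pairs of pants. So for almost all $(h_\alpha,h_\beta)$, Propositions 5 and 6 identify the integral against $\mu^{h_\alpha,h_\beta}$ with the inner integral in (12). For continuous $f$, both depend continuously on $(h_\alpha,h_\beta)$, since the coordinates of Proposition 5 show that the integrands are supported in compact sets, locally uniformly. Hence they agree for all $(h_\alpha,h_\beta)$, as is needed for the one-holed torus. The agreement extends to Borel functions $f$.

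Deficits add by Proposition 3. Finally, the volumes of $\mathcal M(S')$ grow polynomially in the boundary lengths by induction, so the bound in Proposition 6 gives absolute convergence. ∎

The space $\mathcal X_a$ also contains representations outside $\mathcal T_{g,n}$. The next result shows that they do not affect the total.

**Proposition 11.** *The group $\Gamma$ has a partition of unity on $\mathcal T_{g,n}$, the function $\Psi$ is integrable over $\mathcal M_{g,n}$, and*

$$
\int_{\mathcal M_{g,n}}L_1\Psi\,d\mu=\sum_{[a]}\int_{\mathcal X_a/\Gamma_a}\Psi\,\mathcal G_a\,d\mu ,\tag{13}
$$

*where the sum is over the finitely many $\Gamma$-orbits of loops.*

*Proof.* Let $\theta_a$ be a partition of unity for $\Gamma_a$. On $\mathcal T_{g,n}$, the translates of $\sum_{[a]}\theta_a|\mathcal G_a|$ sum to $\sum_a|\mathcal G_a|$, which lies in $[L_1,\infty)$ by Proposition 9. Dividing by this sum gives a partition of unity for $\Gamma$.

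The right side of (13) is an absolutely convergent integral over the quotient by $\Gamma$ of the set of pairs $(\rho,a)$ with $\rho\in\mathcal X_a$. For generic $\rho$, this condition says that $a$ crosses every curve of $E(\rho)$. By Proposition 9, the pairs with $E(\rho)=\emptyset$ contribute the left side, which in particular converges absolutely. It remains to show that the other pairs contribute zero.

Let $E\neq\emptyset$ be a multicurve, and let $a$ be a loop crossing all of its components. Follow a lift of $a$ from $\infty$ until the first moment at which it has met every component. At that moment it crosses a lift $b$ of some $\beta\in E$, and it has met no other lift of $\beta$. We divide the integral according to the $\Gamma$-orbit of $(E,b)$, where $b$ is taken modulo $\gamma_1$, and show that each part vanishes.

Fix $(E,b)$ and let $\Lambda\subset\Gamma$ be its stabiliser. Let $\mathcal X^E$ be the set of generic $\rho$ with $E(\rho)=E$, and let $\mathcal L$ be the set of loops that end in the open interval $\mathcal I$ beneath $b$. The part in question is

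$$
\int_{\mathcal X^E}\psi\,d\mu,\qquad\psi=\sum_{[a]\in\mathcal L/\Lambda}\theta'_a\,\Psi\,\mathcal G_a .
$$

Here $\theta'_a$ is a partition of unity for $\Lambda_a=\Lambda\cap\Gamma_a$, obtained by summing $\theta_a$ over cosets. Let $\psi^+$ be the same sum with absolute values. It is integrable.

The twist $T$ about $\beta$ is central in $\Lambda$. Lift it so that it fixes the component of the complement of the lifts of $\beta$ that is adjacent to $\infty$. This lift fixes $b$ and moves every point of $\mathcal I$ in the same direction. So for $\xi=a_-$ with $a\in\mathcal L$, and a suitable choice of direction, $\mathcal J=[\xi,T\xi]$ is a fundamental domain for $T$ on $\mathcal I$.

The simple geodesics ending in a compact subinterval of $\mathcal I$ cross every curve of $E$ at an angle bounded below. Being simple, they cannot follow any of those curves for long. So Proposition 9 applies to $\mathcal J$. Since $F_\rho(T\xi)=F_{\rho\circ T}(\xi)$, it gives

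$$
\sum_{a\in\mathcal J}\mathcal G_a(\rho)=F_{\rho\circ T}(\xi)-F_\rho(\xi).\tag{14}
$$

It also shows that $F_\rho(\xi)$ and $\sum_{a\in\mathcal J}|\mathcal G_a(\rho)|$ are bounded along each $T$-orbit.

As $\rho(\beta)$ is elliptic, the $T$-orbits are relatively compact. So $\mathcal X^E$ is a countable union of $T$-invariant sets of finite measure. Let a bar denote conditional expectation on the $T$-invariant sets. This operation preserves integrals and commutes with $\Lambda$. Moreover, $\overline{\mathcal G_a}$ depends only on the class of $a$ in $\mathcal L/\langle T\rangle$, and $\Lambda_a$ maps isomorphically onto the stabiliser of that class in $\Lambda/\langle T\rangle$. Hence

$$
\sum_{\sigma\in\Lambda/\langle T\rangle}\overline{\psi^+}\circ\sigma=|\Psi|\sum_{a\in\mathcal J}\overline{|\mathcal G_a|}<\infty,\qquad
\sum_{\sigma\in\Lambda/\langle T\rangle}\overline\psi\circ\sigma=\Psi\sum_{a\in\mathcal J}\overline{\mathcal G_a}=0 .
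$$

The last equality holds because (14) is a coboundary.

Where the first sum vanishes, so does $\overline\psi$. Elsewhere, dividing $\overline{\psi^+}$ by that sum gives a partition of unity $\theta$ for $\Lambda/\langle T\rangle$. Therefore

$$
\int\psi\,d\mu=\int\overline\psi\,d\mu=\int\theta\sum_\sigma\overline\psi\circ\sigma\,d\mu=0 .\qquad∎
$$

*Proof of Theorem 1.* We first evaluate the characters. With $l_m=\lambda_m+N-m$, the Weyl character formula gives the identity [GP]

$$
\frac{\mathrm{ch}_\lambda(\operatorname{diag}(z,1,\dots,1))}{\dim\lambda}=\frac{(N-1)!}{(z-1)^{N-1}}\sum_{m=1}^N\frac{z^{l_m}}{\prod_{j\neq m}(l_m-l_j)} .
$$

The matrix $r(\eta)$ is conjugate to $e^{iX}\operatorname{diag}(e^{2iX},1,\dots,1)$. It follows that

$$
\frac{\sin^{N-1}X}{(N-1)!}\,\frac{\mathrm{ch}_\lambda(r)}{\dim\lambda}=\sum_{m=1}^N\frac{e^{i\nu_mX}}{\prod_{j\neq m}(i\nu_m-i\nu_j)}=:\varphi_\lambda(X),\qquad\int_0^\infty e^{-tX}\varphi_\lambda(X)\,dX=\prod_{m=1}^N\frac1{t-i\nu_m}.
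$$

Normalised characters are multiplicative after averaging over conjugacy classes. So in (12), the factor $\mathrm{ch}_\lambda(-r_2u_\beta r_1u_\alpha)\,d\omega_1d\omega_2$ may be replaced by

$$
\frac{(-1)^{|\lambda|}}{\dim\lambda}\,\mathrm{ch}_\lambda(u_\alpha)\,\mathrm{ch}_\lambda(u_\beta)\,\varphi_\lambda(X_1)\varphi_\lambda(X_2)\,dX_1\,dX_2 .\tag{15}
$$

For $(g,n)=(0,3)$, the curves $\alpha$ and $\beta$ are the inverses of $\gamma_2$ and $\gamma_3$. Proposition 5, equation (15) and orthogonality of characters give the theorem with $W^\lambda_{0,3}=\varphi_\lambda*\varphi_\lambda$, in agreement with (3).

In general, substitute (12) and (15) into (13), with $\lambda=\lambda^{(1)}$. Each component of $S'$ then carries $\mathrm{ch}_\lambda$ on at least one boundary curve. By induction, or by orthogonality for an annulus, the integral vanishes unless every $\lambda^{(i)}$ equals $\lambda$. In that case the factors $(-1)^{|\lambda|}/\dim\lambda$ multiply to the power in the theorem.

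The orbits of loops correspond to the terms of Mirzakhani's recursion. If $S'$ has no annular component, they give the connected term and the ordered splittings in the second line of (1). If $P$ contains $\gamma_j$, the two orientations of the loop give opposite signs to $L_j$, so they combine to

$$
\tfrac12\big(D_\Theta(L_1,x,L_j)+D_\Theta(L_1,x,-L_j)\big),\qquad\Theta=X_1-X_2,
$$

in place of $R(L_1,L_j,x)$. For $(g,n)=(1,1)$ there is one orbit, and it gives $\frac12\int xD_\Theta(L,x,x)\,dx$.

Differentiating in $L_1$ shows that these are the kernels $D$ and $R$ built from

$$
H_\Theta(x,y)=\tfrac12\big(H(x,y+2i\Theta)+H(x,y-2i\Theta)\big).
$$

Mirzakhani's case of (2) extends analytically to $|\operatorname{Im}y|<2\pi$. So $H_\Theta$ satisfies (2) with $b(z)=\cos(2\Theta z)\,2\pi z/\sin2\pi z$.

Thus the density in Theorem 1 obeys the recursion (1), with products replaced by convolutions in $Q$, and with $b(z)$ replaced by

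$$
\frac{2\pi z}{\sin2\pi z}\int_0^Q\varphi_\lambda(X)\,\varphi_\lambda(Q-X)\cos\big(2(2X-Q)z\big)\,dX .
$$

The coefficients of this series are exponential polynomials in $Q$, so the recursion defines functions for all $Q\geq0$. The Laplace transform turns convolutions into products, and sends the series to

$$
\frac{2\pi z}{\sin2\pi z}\prod_{m=1}^N\frac1{(t-i\nu_m)^2+4z^2}=\frac1{\prod_m(t-i\nu_m)^2}\,\exp\sum_{j\geq1}\Big(\zeta(2j)+\sum_{m=1}^N\frac1{(\nu_m+it)^{2j}}\Big)\frac{(4z^2)^j}{j}.
$$

The exponential is the series $b(z)$ at the values of $\zeta_{2j}$ in (3). The prefactor is also the transform of $W^\lambda_{0,3}$, so it occurs once for each of the $|\chi|$ pairs of pants. This gives (3) and completes the induction. ∎
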